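\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1.25in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\usepackage[parfill]{parskip}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{rmain}{Theorem~\ref{thm:main}}
\newtheorem*{rexc}{Theorem~\ref{thm:exceptions}}
\newtheorem*{rclose}{Corollary~\ref{cor:close}}
\newtheorem*{rsimply}{Corollary~\ref{cor:simply}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\DeclareMathOperator\Diff{Diff}
\DeclareMathOperator\Isom{Isom}
\DeclareMathOperator\Sep{Sep}
\DeclareMathOperator\SO{SO}
\DeclareMathOperator\sign{sign}
\newcommand{\BDiff}{B\!\Diff}
\newcommand{\Mob}{\text{\textup{M\"ob}}}
\newcommand{\hq}{/\!\!/}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
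\newcommand{\C}{\mathbb{C}}
\newcommand{\RP}{\mathbb{R}\mathrm{P}}
\newcommand{\CP}{\mathbb{C}\mathrm{P}}

\title{Rokhlin's theorem for families of 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a closed oriented $3$-manifold with no prime summand equal to $T^3$, $\RP^3$, or the quotient of $S^3$ by the binary tetrahedral, octahedral or icosahedral group. We show that every oriented smooth $M$-bundle becomes, over a finite cover of its base, the fiberwise boundary of a smooth bundle of compact oriented $4$-manifolds. For each of the five excluded manifolds this is false.
\end{abstract}

\maketitle

\section*{Introduction}

Let $M$ be a closed, connected, oriented smooth $3$-manifold, and let $\Diff^+(M)$ be its group of orientation-preserving diffeomorphisms. Rokhlin \cite{Rokhlin} showed that $M$ is the boundary of a compact oriented $4$-manifold. We ask whether this filling can be chosen continuously when $M$ varies in a fiber bundle. Five prime manifolds behave differently from all the others, and we call them \emph{exceptional}. They are
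\[
T^3,\qquad \RP^3,\qquad S^3/T^*,\qquad S^3/O^*,\qquad S^3/I^*,
\]
where $T^*,O^*,I^*\subset S^3$ are the binary tetrahedral, octahedral and icosahedral groups. The paper has two main theorems.

\begin{rmain}
Suppose that no prime summand of $M$ is exceptional. Then there are a compact oriented smooth $4$-manifold $W$ with $\partial W=M$ and an open subgroup $G\le \Diff^+(M)$ of finite index such that
\[
\partial\colon BG_W\longrightarrow BG
\]
has a section, where $G_W\le\Diff^+(W)$ is the preimage of $G$.
\end{rmain}

Equivalently, every oriented smooth $M$-bundle is a fiberwise boundary over a finite cover of its base. The fiber $W$ of the filling and a bound for the degree of the cover depend only on $M$. Among prime manifolds the hypothesis cannot be weakened.

\begin{rexc}
For each exceptional manifold $M$ there is an oriented smooth $M$-bundle which is not the fiberwise boundary of a smooth bundle of compact oriented $4$-manifolds over any finite cover of its base. The base can be taken to be $S^1\vee S^2$ if $M=T^3$, and $S^4$ in the other four cases.
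\end{rexc}

For example, the bundle $S^7/I^*\to S^4$ of Poincar\'e spheres has no smooth fiberwise filling, whatever $4$-manifold is proposed as the fiber. We do not determine which reducible manifolds with an exceptional summand satisfy the conclusion of Theorem~\ref{thm:main}, nor when one can take $G=\Diff^+(M)$.

Theorem~\ref{thm:main} has several direct consequences. Looping the section gives a weak equivalence of spaces and an isomorphism of groups
\[
G_W\simeq \Diff_\partial(W)\times G,\qquad \pi_0G_W\cong \pi_0\Diff_\partial(W)\rtimes\pi_0G .
\]
Thus a finite index subgroup of the mapping class group of $M$ lifts homomorphically to that of a single $4$-manifold, and $\pi_k\Diff(W)\to\pi_k\Diff(M)$ is split surjective for all $k\ge1$. The theorem also allows families of $4$-manifolds to be closed up.

\begin{rclose}
Let $X$ be a compact oriented $4$-manifold such that no component of $\partial X$ has an exceptional prime summand. Over a finite cover of its base, every oriented smooth $X$-bundle embeds fiberwise in a smooth bundle of closed oriented $4$-manifolds.
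\end{rclose}

Over a simply connected base no cover is needed, and $T^3$ is no longer an exception.

\begin{rsimply}
If $M$ has none of $\RP^3$, $S^3/T^*$, $S^3/O^*$, $S^3/I^*$ as a prime summand, then every oriented smooth $M$-bundle over a simply connected CW complex is a fiberwise boundary.
\end{rsimply}

The closest earlier result is due to Boyd, Bregman and Steinebrunner \cite{BBS-handlebodies}. Extending a theorem of Laudenbach and Po\'enaru \cite{LP} to families, they proved that every topological bundle with fiber $(S^1\times S^2)^{\#g}$ is the boundary of a bundle of $4$-dimensional handlebodies. For general $M$, bundles over the circle were treated by Melvin \cite{Melvin}, who showed that each orientation-preserving diffeomorphism of $M$ extends over some $4$-manifold depending on the diffeomorphism. There are also gauge-theoretic obstructions to extending families of diffeomorphisms over particular fillings, see for instance \cite{KPT}. Theorem~\ref{thm:exceptions} differs from these in that it excludes all fillings at once.

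Ebert \cite{Ebert} proved by index theory that the rational generalised Miller--Morita--Mumford classes of $3$-manifold bundles vanish. These classes vanish on fiberwise boundaries \cite{GT}, and finite covers are injective on rational cohomology, so Theorem~\ref{thm:main} gives a geometric reason for his result whenever it applies. The four bundles over $S^4$ in Theorem~\ref{thm:exceptions} cannot be detected by a characteristic class that vanishes on boundaries, since they do bound after pullback along a degree one map $\CP^2\to S^4$. We detect them by a Diophantine equation, obtained in the manner of Milnor's invariant of homotopy $7$-spheres \cite{Milnor}.

\subsection*{Outline of paper}
Section~\ref{sec:prelim} fixes terminology and recalls what we need about diffeomorphism groups of irreducible $3$-manifolds. Section~\ref{sec:sep} constructs a fiberwise cobordism from $M$ to the disjoint union of its irreducible summands. As in \cite{BBS-handlebodies}, it rests on the contractible poset of separating systems of \cite{BBS-finite}, but we glue by M\"obius transformations where they use the Alexander trick. Section~\ref{sec:circle} fills families of Seifert fibrations. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof} and Theorem~\ref{thm:exceptions} in Section~\ref{sec:exceptions}.

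\section{Fiberwise preliminaries}\label{sec:prelim}

Unless stated otherwise, manifolds are smooth and oriented, bundles have structure group $\Diff^+$, and base spaces are connected CW complexes. A fiberwise metric, collar or vector field is smooth on each fiber and varies continuously in the $C^\infty$-topology.

\begin{defn}
Two bundles $E_0,E_1\to B$ of closed $3$-manifolds are \emph{cobordant} if there is a bundle of compact $4$-manifolds over $B$ whose fiberwise boundary is isomorphic to $E_0\sqcup -E_1$. A bundle \emph{bounds} if it is cobordant to the empty bundle. It \emph{virtually bounds} if its pullback to some finite cover of $B$ bounds.
\end{defn}

Trivial bundles bound, by Rokhlin's theorem. Cobordisms can be glued along fiberwise collars, so a bundle cobordant to one that virtually bounds also virtually bounds. If the fiber is disconnected, we may pass to a finite cover over which its components are not permuted and treat them one at a time. Finally, suppose that a homomorphism $H\to\Diff^+(N)$ is a weak equivalence onto an open subgroup of finite index. Then the structure group of any $N$-bundle reduces to $H$ over a finite cover.

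We use geometrisation, together with the following known results. They are due to Waldhausen \cite{Waldhausen}, Hatcher \cite{Hatcher76,Hatcher83,Hatcher99}, Ivanov \cite{Ivanov}, Gabai \cite{Gabai}, Hong--Kalliongis--McCullough--Rubinstein \cite{HKMR}, McCullough--Soma \cite{MS} and Bamler--Kleiner \cite{BK1,BK2,BK3}. For (1) and (2) see the overview in \cite[\S4.1]{BBS-finite}, for (3) see \cite[Chapter 3]{HKMR}, and for (4) see \cite[Theorem 1]{Hatcher99} or \cite[Corollary 5.21]{BBS-finite}.

\begin{thm}\label{thm:known}
Let $N$ be a compact connected irreducible $3$-manifold whose boundary is empty or a union of tori.
\begin{enumerate}
\item If the interior of $N$ is hyperbolic of finite volume, or $N$ is a torus bundle with Anosov monodromy, then $\Diff(N)$ has finitely many components and each is weakly contractible.
\item If $N$ is closed, Seifert fibered and not Haken, then $\pi_0\Diff(N)$ is finite and $\Isom_0(N)\to\Diff_0(N)$ is a weak equivalence for a locally homogeneous metric. If $\pi_1N$ is finite the metric is round. Otherwise $\Isom_0(N)$ is the circle that rotates the Seifert fibers.
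\item If $N$ is Haken and Seifert fibered, then the inclusion of the fiber-preserving subgroup $\Diff_f(N)\to\Diff(N)$ is a weak equivalence onto a union of components. The Seifert fibration is unique up to isotopy unless $N$ is $S^1\times D^2$, $T^2\times I$, $T^3$, the twisted $I$-bundle over the Klein bottle, the flat manifold with holonomy $\Z/2$, or the Hantzsche--Wendt manifold.
\item If $N$ is closed and not a torus bundle, and $\mathcal T\subset N$ is its system of JSJ tori, then the inclusion $\Diff(N,\mathcal T)\to\Diff(N)$ of the setwise stabiliser is a weak equivalence.
\end{enumerate}
\end{thm}

\begin{lem}\label{lem:seifert-reduction}
Let $N$ be a Haken Seifert fibered manifold other than $S^1\times D^2$, $T^2\times I$ and $T^3$. For a suitable Seifert fibration of $N$, the structure group of every $N$-bundle reduces over a finite cover to fiber-preserving diffeomorphisms.
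\end{lem}

\begin{proof}
By Theorem~\ref{thm:known}(3) it suffices to find a Seifert fibration whose isotopy class has a finite orbit under $\pi_0\Diff(N)$, and only three manifolds need comment. The twisted $I$-bundle over the Klein bottle and the Hantzsche--Wendt manifold have finite mapping class groups. Every diffeomorphism of the flat manifold with holonomy $\Z/2$ is isotopic to an affine one, by the theorems of Waldhausen and Bieberbach. Affine maps preserve the Seifert fibration by geodesics parallel to the axis of the holonomy.
\end{proof}

\section{Conformal separating systems}\label{sec:sep}

In this section $M$ is closed, connected and not irreducible. Let $P_1,\dots,P_n$ be its irreducible prime summands, so that $M$ is the connected sum of the $P_i$ and some copies of $S^1\times S^2$. We allow $n=0$.

A separating system $\Sigma\subset M$, in the sense of \cite[\S3]{BBS-finite}, is a finite disjoint union of $2$-spheres which cuts $M$ into punctured irreducible manifolds. We call these the \emph{pieces} of $\Sigma$, and call a piece \emph{spherical} if it is a punctured $S^3$. The other pieces are punctured copies of $P_1,\dots,P_n$. Let $\Sep_p(M)$ be the space of chains $\Sigma_0\subseteq\dots\subseteq\Sigma_p$ of separating systems. By \cite[Proposition 3.12]{BBS-finite}, the fat realisation $\|\Sep_\bullet(M)\|$ is weakly contractible.

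We will attach to $\Sigma$ a contractible choice of extra data which determines a cobordism, and which determines the same cobordism when spheres are forgotten. The construction is the classical one behind Schottky groups and conformal connected sums \cite{Kulkarni}. Let $\Mob\simeq\SO(4)$ be the group of orientation-preserving M\"obius transformations of $S^3$. It acts on $D^4$, regarded as compactified hyperbolic space. A closed round ball $C\subset S^3$ spans a closed half-space $\widehat C\subset D^4$, whose frontier is a $3$-disc that we call its \emph{wall}. Disjoint balls span disjoint half-spaces.

\begin{defn}\label{def:thickening}
A \emph{thickening} of a separating system $\Sigma$ consists of the following data.
\begin{enumerate}
\item For each sphere $S\subset\Sigma$, a germ along $S$ of an orientation-preserving embedding of $M$ in $S^3$ taking $S$ to a round sphere, given up to $\Mob$.
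\end{enumerate}
In such a chart each side of $S$ lies in one of two complementary round balls, and we cap it off with the other. This turns each piece $v$ into a closed smooth manifold $P_v$ containing disjoint \emph{caps}. A neighbourhood of each cap is identified, up to $\Mob$, with a neighbourhood of a round ball in $S^3$.
\begin{enumerate}
\setcounter{enumi}{1}
\item For each spherical piece $v$, an orientation-preserving diffeomorphism $P_v\to S^3$ which is M\"obius near every cap, given up to $\Mob$.
\item For each non-spherical piece $v$ and each cap $C$ of $v$, a germ along $\widehat C$ of an embedding $(D^4,S^3)\to (P_v\times[0,1),P_v\times0)$ which extends the given identification near $C$. The images of the different $\widehat C$ are required to be disjoint.
\end{enumerate}
In a family of thickenings over a compact polyhedron, these data locally have continuous representatives, with the germs defined on common neighbourhoods.
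\end{defn}

A thickening determines a $4$-manifold $W(\Sigma)$, as follows. For a spherical piece $v$ let $X_v$ be the disc $D^4$, with boundary identified with $P_v$ by (2). This is well defined because $\Mob$ acts on $D^4$. For the other pieces let $X_v=P_v\times[0,1]$. In both cases every cap $C$ spans a half-space $\widehat C\subset X_v$. Remove all these half-spaces, keeping their walls.

The two caps belonging to a sphere $S$ are complementary round balls in the chart (1). What remains near their two walls is therefore identified with the two sides of a single wall in $D^4$, and we glue accordingly. The result is a compact smooth oriented cobordism $W(\Sigma)$ from $M$ to
\[
\coprod_{v\text{ non-spherical}}P_v\times 1\;\cong\;P_1\sqcup\dots\sqcup P_n .
\]
A family of thickenings gives a bundle of cobordisms, and the construction is natural for isomorphisms of families.

\begin{lem}\label{lem:forget}
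Let $\Sigma'\subseteq\Sigma$ be separating systems. A thickening of $\Sigma$ induces a thickening of $\Sigma'$ and a diffeomorphism $W(\Sigma')\cong W(\Sigma)$ relative to $M$. These are natural in families and transitive for $\Sigma''\subseteq\Sigma'\subseteq\Sigma$.
\end{lem}

\begin{proof}
Keep the charts (1) for the spheres of $\Sigma'$. Let $v'$ be a piece of $\Sigma'$. As $P_{v'}$ is irreducible, the pieces of $\Sigma$ in $v'$ are arranged in a tree, and at most one of them is non-spherical. Root the tree at that piece if it exists, and anywhere otherwise.

Let $v$ be the root, let $w$ be a piece adjacent to it along a sphere $S$, and let $C$ be the cap of $v$ at $S$. Fix a chart identifying $C$ with a round ball. Exactly one representative of the diffeomorphism $P_w\to S^3$ agrees with this chart near $S$. It carries the other caps $C_1,\dots,C_r$ of $w$ to disjoint round balls in the interior of $C$, and carries $w$ onto the closure of $C\setminus\bigcup C_i$. Its extension to $D^4$ carries the part of $X_w$ used in $W(\Sigma)$ onto the closure of $\widehat C\setminus\bigcup\widehat C_i$.

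Hence, when $S$ is forgotten, the capped-off piece $P_{v\cup w}$ is identified with $P_v$, and the cap $C$ is replaced by $C_1,\dots,C_r$. We give $v\cup w$ the datum (2) of $v$, or the restriction of the datum (3) of $v$ to the new half-spaces. The glued $4$-manifold is unchanged. Now repeat until the tree is exhausted.

The resulting diffeomorphism $P_{v'}\to P_v$ is the unique one which is the identity on $v$ and is M\"obius, in the given charts, on all remaining pieces and caps. It therefore does not depend on the order of the steps. If $v'$ is spherical, a different root changes $P_{v'}\to S^3$ by an element of $\Mob$. The same uniqueness gives naturality and transitivity.
\end{proof}

\begin{lem}\label{lem:extend}
Given a family of separating systems over $\Delta^k$, every family of thickenings of its restriction to $\partial\Delta^k$ extends over $\Delta^k$.
\end{lem}

\begin{proof}
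By isotopy extension we may assume that the family is constant. We extend the three kinds of data in turn, by showing that each ranges over a weakly contractible space once the previous ones are fixed.

For (1), normalise the chart so that it takes $S$ to the equator and a chosen side of $S$ to the northern hemisphere. By uniqueness of tubular neighbourhoods and Smale's theorem \cite{Smale}, the space of such germs is equivalent to $\Diff^+(S^2)\simeq\SO(3)$. The remaining ambiguity is a free action of $\mathrm{PSL}_2(\C)\simeq\SO(3)$, whose orbit maps are weak equivalences. The quotient is thus weakly contractible.

Having extended (1), we obtain bundles over $\Delta^k$ with fibers $P_v$. We trivialise them in such a way that the caps and the germs of their charts are constant.

For (2), let $\mathcal D$ be the space of orientation-preserving diffeomorphisms $P_v\to S^3$ which are M\"obius near the caps. The space of all orientation-preserving diffeomorphisms fibers over the space of germs of smooth embeddings of the caps, and $\mathcal D$ is the preimage of the subspace of M\"obius embeddings. Shrinking the caps to their centres shows that both embedding spaces are equivalent to the space of configurations of framed points in $S^3$. Hence $\mathcal D\simeq\Diff^+(S^3)$, which is equivalent to $\SO(4)$ by Hatcher's theorem \cite{Hatcher83}. So the orbit maps of the free action of $\Mob$ on $\mathcal D$ are weak equivalences, and $\mathcal D/\Mob$ is weakly contractible.

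For (3), write $\widehat C=\{(y,t): |y|^2+t^2\le1,\ t\ge0\}$ in the upper half-space model. Precomposing with $(y,t)\mapsto(y,st)$ for small $s>0$ moves a compact family of embeddings into an arbitrarily thin collar, keeping the images disjoint. Uniqueness of collars then deforms the family to the embedding $(y,t)\mapsto(y,\varepsilon t)$. This space is therefore weakly contractible too.
\end{proof}

\begin{prop}\label{prop:split}
Every $M$-bundle is cobordant to a bundle with fiber $P_1\sqcup\dots\sqcup P_n$.
\end{prop}

\begin{proof}
Let $Z_p$ be the simplicial set whose $k$-simplices are families over $\Delta^k$ of chains $\Sigma_0\subseteq\dots\subseteq\Sigma_p$ together with a thickening of $\Sigma_p$. By Lemma~\ref{lem:forget}, deleting terms of the chain makes $Z_\bullet$ a semi-simplicial object. By Lemma~\ref{lem:extend}, the forgetful map from $Z_p$ to the singular complex of $\Sep_p(M)$ is a trivial Kan fibration. So $\|Z_\bullet\|$ is weakly contractible. The singular simplicial group $\mathcal G$ of $\Diff^+(M)$ acts on $Z_\bullet$, and it follows that
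\[
\|Z_\bullet\hq\mathcal G\|\longrightarrow \|{*}\hq\mathcal G\|\simeq\BDiff^+(M)
\]
is a weak equivalence.

A $k$-simplex of $Z_p\hq\mathcal G$ determines an $M$-bundle over $\Delta^k$ with a thickened separating system. This gives a bundle of cobordisms $W(\Sigma_p)$ over $\Delta^k$, which we pull back to $\Delta^k\times\Delta^p$. Naturality identifies these bundles along faces in the $k$-direction, and Lemma~\ref{lem:forget} does so compatibly in the $p$-direction. They glue to a bundle of cobordisms over the fat realisation whose incoming boundary is the universal $M$-bundle.
\end{proof}

The outgoing boundary of this cobordism defines a map $\BDiff^+(M)\to\BDiff^+(\coprod P_i)$. A map with this source and target is constructed in \cite{BBS-prime}; we will not need to compare the two.

\section{Circle structures}\label{sec:circle}

\begin{defn}
A \emph{circle structure} on a compact $3$-manifold is a nowhere vanishing vector field $\pm\xi$, defined locally up to sign and tangent to the boundary, whose time one flow is the identity and whose generic orbits have minimal period one.
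\end{defn}

A circle structure on $N$ lifts to a circle action on the double cover $\widetilde N\to N$ of choices of sign. The deck transformation reverses this action, so together they give an action of $\mathrm O(2)$ on $\widetilde N$. Nearby actions of a compact group on a closed manifold are canonically conjugate \cite{GK}, so a fiberwise circle structure on a bundle of closed manifolds is locally trivial.

\begin{lem}\label{lem:period}
If the structure group of a bundle preserves a Seifert fibration of the fiber, then the bundle has a fiberwise circle structure tangent to the Seifert fibers.
\end{lem}

\begin{proof}
Choose a fiberwise Riemannian metric. Let $\ell(y)$ be the length of the Seifert fiber through $y$, multiplied by its multiplicity. This function is smooth. Indeed, a fibered neighbourhood of any Seifert fiber is finitely covered by $D^2\times S^1$ with its product fibration, and there $\ell$ is the length of the circles. Take $\pm\xi$ to be $\ell$ times the unit tangent vector.
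\end{proof}

The next construction is the usual filling of a Seifert fibered manifold by a resolved orbifold disc bundle, as in \cite{OW}, carried out fiberwise.

\begin{prop}\label{prop:circle}
A bundle of closed $3$-manifolds with a fiberwise circle structure virtually bounds.
\end{prop}

\begin{proof}
For each fiber $N$ form
\[
X=(\widetilde N\times D^2)/\mathrm O(2).
\]
The two lifts to $\widetilde N$ of a Seifert fiber are disjoint and are exchanged by the reflections in $\mathrm O(2)$. So all stabilisers in $\widetilde N$ are finite groups of rotations, and $X$ is a compact orbifold with boundary $N$. The complement of its zero section is $N\times(0,1]$. As the zero section has codimension two, $X$ is oriented.

The orbifold $X$ has one singular point for each singular Seifert fiber. For a fiber of multiplicity $m$ the local model is $(\nu\oplus\C)/(\Z/m)$, where $\nu$ is the normal plane to the fiber. Both summands are faithful representations by rotations, so the singular point is isolated.

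Pass to a finite cover of the base over which the singular fibers are not permuted and each has a chosen lift to $\widetilde N$. Using the exponential map of a fiberwise $\mathrm O(2)$-invariant metric, we identify a neighbourhood of each section of singular points with a bundle of cones $D^4/(\Z/m)$. Its structure group preserves the two oriented summands $\nu$ and $\C$, and so is the torus $T^2/(\Z/m)$. The Hirzebruch--Jung resolution of $\C^2/(\Z/m)$ is equivariant for this torus and is a diffeomorphism away from the origin \cite[\S2.6]{Fulton}. Replacing each bundle of cones by the associated bundle of resolutions gives the required bundle of smooth $4$-manifolds.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

We first treat the irreducible manifolds that need not be cut along tori.

\begin{lem}\label{lem:geometric}
Let $M$ be closed, irreducible and not exceptional. If $M$ is hyperbolic, Seifert fibered or a torus bundle, then every $M$-bundle virtually bounds.
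\end{lem}

\begin{proof}
If $M$ is hyperbolic or a torus bundle with Anosov monodromy, then by Theorem~\ref{thm:known}(1) the bundle is trivial over a finite cover. All other torus bundles are Seifert fibered. For Seifert fibered $M$, Lemma~\ref{lem:period} and Proposition~\ref{prop:circle} apply as soon as the structure group, over a finite cover, preserves a Seifert fibration. This holds by Lemma~\ref{lem:seifert-reduction} if $M$ is Haken, and by Theorem~\ref{thm:known}(2) if $M$ is not Haken and $\pi_1M$ is infinite.

It remains to consider $M=S^3/\Gamma$, where $\Gamma\subset\SO(4)=(S^3\times S^3)/{\pm1}$ acts freely. Over a finite cover the structure group reduces to $\Isom_0(M)$. This is the image of the identity component $Z_L\times Z_R$ of the centraliser in $S^3\times S^3$ of the preimage of $\Gamma$. Each of $Z_L$ and $Z_R$ is trivial, a circle, or $S^3$.

If one of the two is a circle, it acts on $S^3$ by a Hopf action commuting with $\Gamma$ and with $Z_L\times Z_R$. Its orbits descend to an invariant Seifert fibration of $M$. If both are trivial, then so is the bundle. If both are $S^3$, then $\Gamma\subseteq\{\pm1\}$. As $M\ne\RP^3$ we have $M=S^3$, and a linear sphere bundle bounds its disc bundle.

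In the remaining case we may assume that $Z_L=1$ and $Z_R=S^3$. Then $\Gamma$ is a non-cyclic subgroup of $S^3$ acting by left multiplication. Since $M$ is not exceptional, $\Gamma$ is binary dihedral, and so it normalises a circle subgroup of $S^3$. The orbits of this circle under left multiplication descend to a $Z_R$-invariant Seifert fibration of $M$.
\end{proof}

\begin{prop}\label{prop:irreducible}
If $M$ is closed, irreducible and not exceptional, then every $M$-bundle $E\to B$ virtually bounds.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:geometric} and geometrisation, we may assume that $M$ is not a torus bundle and that its JSJ system $\mathcal T$ is non-empty. Each JSJ piece is then hyperbolic, or is a Haken Seifert fibered manifold other than $S^1\times D^2$ and $T^2\times I$. On each Seifert piece fix a fibration as in Lemma~\ref{lem:seifert-reduction}. By Theorem~\ref{thm:known}(4) the structure group of $E$ reduces to $\Diff^+(M,\mathcal T)$. Over a finite cover we may assume that it preserves each piece, each torus, and each side of each torus.

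The action of the structure group on the first homology of a torus $T\subset\mathcal T$ has finite image. This is clear if $T$ is adjacent to a piece with finite mapping class group, in particular to a hyperbolic piece or a twisted $I$-bundle over the Klein bottle. Otherwise both sides of $T$ carry Seifert fibrations which are unique up to isotopy. Their fiber slopes on $T$ differ, by minimality of $\mathcal T$, and only finitely many elements of $\mathrm{GL}_2(\Z)$ preserve two distinct slopes. After a further finite cover we may thus assume that all these actions are trivial.

The subbundle $Q\subset E$ with fiber $T$ now has structure group $\Diff_0(T^2)$. The inclusion of the translations $T^2\to\Diff_0(T^2)$ is an equivalence \cite{EE}. So $Q$ admits the structure of a principal $T^2$-bundle, and this structure is unique up to fiberwise isotopy. Choose a slope $\alpha$ on $T$ which is not the fiber slope of an adjacent Seifert piece. Let $V_\alpha$ be the solid torus with meridian $\alpha$, with its standard $T^2$-action. Choose a fiberwise tubular neighbourhood $Q\times[-1,1]\subset E$ and attach
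\[
(Q\times_{T^2}V_\alpha)\times[-1,1]
\]
to $E\times[0,1]$ along $Q\times[-1,1]\times\{1\}$. Do this for every torus in $\mathcal T$ and round the corners. We obtain a cobordism from $E$ to the disjoint union of the bundles of JSJ pieces, each Dehn filled fiberwise along the chosen slopes.

Up to isomorphism, such a filled bundle does not depend on the principal structures on its boundary tori, since these are unique up to isotopy. We may therefore choose them anew for each piece $N$.

If $N$ is hyperbolic, then its bundle is trivial over a finite cover by Theorem~\ref{thm:known}(1). Choosing constant principal structures shows that the filled bundle is trivial there as well, so it bounds.

If $N$ is Seifert fibered, then over a finite cover its bundle has a fiberwise circle structure, by Lemmas~\ref{lem:seifert-reduction} and~\ref{lem:period}. The monodromy on the homology of each boundary torus is trivial, so the circle structure restricts there to a free circle action. The equivariant diffeomorphisms of such a torus which act trivially on homology have the form
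\[
(\theta,\varphi)\longmapsto(f(\theta),\varphi+g(\theta)),\qquad f\in\Diff^+(S^1),\quad g\colon S^1\to S^1\text{ of degree }0 .
\]
This group deformation retracts onto the translations. So we can choose the principal structure in such a way that the circle acts as a subgroup of $T^2$. This subgroup has no fixed points on $V_\alpha$, because $\alpha$ is not the fiber slope. Gluing along invariant collars, we extend the circle structure over the filled bundle, which then virtually bounds by Proposition~\ref{prop:circle}.
\end{proof}

\begin{thm}\label{thm:main}
Let $M$ be a closed connected oriented $3$-manifold with no exceptional prime summand. Then there are a compact oriented smooth $4$-manifold $W$ with $\partial W=M$ and an open subgroup $G\le\Diff^+(M)$ of finite index such that $\partial\colon BG_W\to BG$ has a section, where $G_W\le\Diff^+(W)$ is the preimage of $G$.
\end{thm}

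\begin{proof}
Consider the universal $M$-bundle over a CW model of $\BDiff^+(M)$. If $M$ is irreducible, this bundle virtually bounds by Proposition~\ref{prop:irreducible}. Otherwise it is cobordant, by Proposition~\ref{prop:split}, to a bundle whose fiber is the disjoint union of the irreducible summands of $M$. That bundle virtually bounds by Proposition~\ref{prop:irreducible}, and hence so does the universal bundle.

A connected finite cover of $\BDiff^+(M)$ has the form $BG$ for an open subgroup $G$ of finite index. Choose one over which the bundle bounds, and let $W$ be the fiber of the filling. The classifying map $BG\to\BDiff^+(W)$ is a lift of $BG\to\BDiff^+(M)$ up to homotopy. It therefore factors through the covering space $BG_W$ and gives the section.
\end{proof}

The two corollaries from the introduction follow quickly.

\begin{cor}\label{cor:close}
Let $X$ be a compact oriented $4$-manifold such that no component of $\partial X$ has an exceptional prime summand. Over a finite cover of its base, every $X$-bundle embeds fiberwise in a bundle of closed oriented $4$-manifolds.
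\end{cor}

\begin{proof}
By Theorem~\ref{thm:main} the fiberwise boundary bounds over a finite cover. Glue on such a filling with its orientation reversed.
\end{proof}

\begin{cor}\label{cor:simply}
If $M$ has none of $\RP^3$, $S^3/T^*$, $S^3/O^*$, $S^3/I^*$ as a prime summand, then every $M$-bundle over a simply connected base bounds.
\end{cor}

\begin{proof}
The base has no non-trivial connected covers, so by Propositions~\ref{prop:split} and~\ref{prop:irreducible} only bundles with fiber $T^3$ remain to be filled. Their structure group reduces to $\Diff_0(T^3)$, and hence to fiber-preserving diffeomorphisms by Theorem~\ref{thm:known}(3). Now apply Lemma~\ref{lem:period} and Proposition~\ref{prop:circle}.
\end{proof}

\section{Families that do not bound}\label{sec:exceptions}

In this section cohomology has rational coefficients. We discard closed components of fillings, so that a filling of a connected manifold is connected. We begin with the $3$-torus.

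\begin{prop}\label{prop:torus}
There is a $T^3$-bundle over $S^1\vee S^2$ which does not virtually bound.
\end{prop}

\begin{proof}
Let $A\in\mathrm{SL}_3(\Z)$ have characteristic polynomial $t^3-t-1$. No eigenvalue of $A$ has modulus one. So for $k\ge1$ the matrix $A^k$ has no rational eigenvalue, and it acts irreducibly on $H^1(T^3)$. Over $S^1$ take the mapping torus of $A$. Over $S^2$ take the principal $T^3$-bundle whose clutching loop is a non-zero class $a\in\pi_1T^3$.

Suppose that the bundle bounds over the $k$-fold cover, and let $W$ be the fiber of the filling. Let $L^j\subseteq H^j(T^3)$ be the image of $H^j(W)$. By Poincar\'e--Lefschetz duality, $L^3=0$ and $L^2$ is the annihilator of $L^1$ under the cup product. Since $L^3=0$, the subspace $L^1$ is not all of $H^1(T^3)$. It is invariant under $A^k$, so $L^1=0$, and hence $L^2=H^2(T^3)$.

The clutching loop of the filling over a lift of $S^2$ is a map $S^1\times W\to W$ whose restriction to the boundary is homotopic to translation by $a$. Pulling back along it and integrating over $S^1$ gives a map $H^2(W)\to H^1(W)$. On $H^*(T^3)=\Lambda^*H^1(T^3)$ the corresponding operation is contraction with $a$, which must therefore send $L^2$ into $L^1$. But this contraction is non-zero on $H^2(T^3)$.
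\end{proof}

This argument also rules out fillings by topological manifolds. For the spherical examples we use smoothness, through the relation $p_2=e^2$ for oriented vector bundles of rank four.

Let the circle act without fixed points on a closed connected $3$-manifold $M$, and let $X$ be a compact connected $S^1$-manifold with boundary $M$. Fix a non-zero class $x\in H^2(BS^1)$. For an equivariant class $u$ on $X$ put
\[
I(u)=\sum_{F}\int_F\frac{u|_F}{e(\nu_F)},
\]
where $F$ runs over the components of the fixed set and $e(\nu_F)$ is the equivariant Euler class of the normal bundle. Let $L=1+\frac13p_1+\frac1{45}(7p_2-p_1^2)+\cdots$ be the Hirzebruch class. Define rational numbers $\eta_i$ by
\[
\eta(x)=I(L(TX))-\sign(X)=\eta_{-2}x^{-2}+\eta_0+\eta_2x^2+\cdots .
\]
Let $q\colon\CP^2\to S^4$ be the map that collapses $\CP^1$.

\begin{lem}\label{lem:equation}
Let $E\to S^4$ be an $M$-bundle such that $q^*E\cong S^5\times_{S^1}M$. If $E$ bounds a bundle whose fiber has Euler characteristic $\chi$ and signature $\sigma$, then
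\begin{equation}\label{eq:diophantine}
9(\sigma+\eta_0)^2-7\chi^2=-45\,\eta_{-2}\,\eta_2 .
\end{equation}
\end{lem}

\begin{proof}
Put $N=S^5\times_{S^1}M$. In degrees at most four its cohomology is that of the $2$-dimensional orbit space $M/S^1$, so $H^3(N)=H^4(N)=0$.

Let $\pi\colon Y\to\CP^2$ be any fiberwise filling of $N$, with fiber $F$. Every $u\in H^4(Y)$ has a unique lift $\bar u\in H^4(Y,N)$. We define a symmetric form on $H^4(Y)$ by integration along the fibers:
\[
\pi_!(\bar u\,v)=\langle u,v\rangle\,x^2\in H^4(\CP^2).
\]
Let $c=\pi^*x^2$, and let $e$ and $p$ be the Euler class and the first Pontryagin class of the vertical tangent bundle. By uniqueness, $\bar e$ is the Euler class relative to the outward normal field. The Poincar\'e--Hopf theorem then gives
\begin{equation}\label{eq:euler}
\langle c,e\rangle=\chi(F).
\end{equation}

We claim that the three numbers
\begin{equation}\label{eq:invariants}
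\langle c,c\rangle,\qquad \langle c,p\rangle-3\sign(F),\qquad 7\langle e,e\rangle-\langle p,p\rangle
\end{equation}
do not depend on the filling. Given a second filling $Y'$ with fiber $F'$, form the bundle $Z=Y\cup_N-Y'$ with closed fiber $F''=F\cup-F'$. Then $H^4(Z)$ is the orthogonal sum of $H^4(Y)$ and $H^4(Y')$, the latter with its form negated. By Novikov additivity, $\sign(F'')=\sign(F)-\sign(F')$. It therefore suffices to show that the three numbers vanish for $Z$.

The first vanishes because $x^4=0$ on $\CP^2$, and the second by the signature theorem for $F''$. For the third, let $V$ be the vertical tangent bundle of $Z$. The base is simply connected, so $\sign(Z)=\sign(\CP^2)\sign(F'')=\sign(F'')$ by \cite{CHS}. On the other hand, the signature theorem gives $\sign(Z)=\int_ZL_2(V)+\sign(F'')$. Hence $\int_ZL_2(V)=0$, and $45L_2(V)=7e^2-p^2$. This proves the claim.

For the filling $Y=S^5\times_{S^1}X$, the classes $c$, $e$ and $p$ come from equivariant classes on $X$, which lift uniquely to $H^4_{S^1}(X,M)$. For such classes the localisation formula \cite{AB} gives $\langle u,v\rangle x^2=I(uv)$. So the numbers \eqref{eq:invariants} are $\eta_{-2}$, $3\eta_0$ and $45\eta_2$.

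Now suppose that $Y_0\to S^4$ is a filling of $E$ with fiber $W$, and take $Y=q^*Y_0$. Since $W$ is connected with non-empty boundary, $H^4(W)=0$. By the Wang sequence, $H^4(Y_0)$ is spanned by the class pulled back from $S^4$. Thus on $Y$ we have $e=\lambda c$ and $p=\mu c$ for some $\lambda,\mu\in\Q$. From \eqref{eq:euler} and \eqref{eq:invariants} we obtain
\[
\lambda\,\eta_{-2}=\chi,\qquad \mu\,\eta_{-2}=3(\sigma+\eta_0),\qquad (7\lambda^2-\mu^2)\,\eta_{-2}=45\,\eta_2 .
\]
Multiplying the last equation by $\eta_{-2}$ gives \eqref{eq:diophantine}.
\end{proof}

\begin{thm}\label{thm:exceptions}
For each exceptional manifold $M$ there is an $M$-bundle which does not virtually bound. Its base is $S^1\vee S^2$ if $M=T^3$, and $S^4$ otherwise.
\end{thm}

\begin{proof}
By Proposition~\ref{prop:torus} we may assume that $M=S^3/\Gamma$, where $\Gamma\subset\mathrm{SU}(2)$ is one of $\{\pm1\}$, $T^*$, $O^*$, $I^*$. The orientation of $M$ does not affect whether a bundle bounds. Let $z\in S^1$ act on $\C^2$ by $\mathrm{diag}(z,z^3)$ if $\Gamma=\{\pm1\}$, and by the scalar $z$ otherwise. The induced action on $M$ has no fixed points.

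This action factors through the action on $M$ of a simply connected group $K$. In the first case $K=\mathrm{Spin}(4)$, since the sum of the two weights is even. In the other cases $K$ is the group $\mathrm{Sp}(1)\subset\SO(4)$ that commutes with $\mathrm{SU}(2)$. As $BK$ is $3$-connected, the map $\CP^2\to BS^1\to BK$ factors up to homotopy through $q$. This defines an $M$-bundle $E\to S^4$ with $q^*E\cong S^5\times_{S^1}M$. When $K=\mathrm{Sp}(1)$ the map $S^4\to BK$ generates $\pi_4$, so $E$ is the bundle $S^7/\Gamma\to S^4$.

Let $X$ be the preimage of $D^4/\Gamma$ in the minimal resolution of $\C^2/\Gamma$. The circle action lifts to $X$, and all its fixed points lie on the exceptional curves. We take $x$ to be the first Chern class of the character $z^2$, and measure weights in multiples of $x$. An isolated fixed point with weights $(a,b)$ contributes $\coth(ax)\coth(bx)$ to $I(L(TX))$.

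For $\Gamma=\{\pm1\}$ the resolution has the two charts $(z_1^2,z_2/z_1)$ and $(z_2^2,z_1/z_2)$. So there are two fixed points, with weights $(1,1)$ and $(3,-1)$. Since $\sign(X)=-1$,
\[
\eta(x)=1+\coth^2x-\coth x\coth3x .
\]

For $\Gamma=T^*,O^*,I^*$ the exceptional curves are spheres of self-intersection $-2$, arranged in the Dynkin diagram $E_6$, $E_7$, $E_8$. The diagram has a central vertex and three arms of lengths $m_i-1$, where
\[
(m_1,m_2,m_3)=(2,3,3),\ (2,3,4),\ (2,3,5)
\]
respectively. The intersection form is negative definite, so $\sign(X)=-1-\sum_i(m_i-1)$.

The form $dz_1\wedge dz_2$ extends to a nowhere vanishing form on the resolution, so the two tangent weights at every fixed point add up to $1$. The central sphere contains three fixed points and is therefore fixed, with normal weight $1$. It contributes $-2\frac{d}{dx}\coth x=2\coth^2x-2$. Moving outwards along the $i$-th arm, we meet isolated fixed points with weights $(-k,k+1)$ for $1\le k\le m_i-1$. Their contributions telescope, by the identity
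\[
\coth(kx)\coth((k+1)x)=1+\coth x\,\bigl(\coth(kx)-\coth((k+1)x)\bigr),
\]
and we find
\[
\eta(x)=-1-\coth^2x+\sum_{i=1}^3\coth x\coth(m_ix).
\]

We expand these functions using
\[
\coth x\coth(mx)=\frac1{mx^2}+\frac{m+m^{-1}}3+\frac{5m-m^3-m^{-1}}{45}\,x^2+\cdots .
\]
The coefficients, and equation \eqref{eq:diophantine} with denominators cleared, are as follows.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|ccc|l}
M&\eta_{-2}&3\eta_0&45\eta_2&\text{equation}\\ \hline
\RP^3&2/3&5/3&46/3&(9\sigma+5)^2-7(3\chi)^2=-92\\
S^3/T^*&1/6&25/6&-157/6&(18\sigma+25)^2-7(6\chi)^2=157\\
S^3/O^*&1/12&61/12&-697/12&(36\sigma+61)^2-7(12\chi)^2=697\\
S^3/I^*&1/30&181/30&-3421/30&(90\sigma+181)^2-7(30\chi)^2=3421
\end{array}
\]
None of these equations has an integer solution. The numbers $-92$, $157$ and $3421$ are congruent to $6$, $3$ and $5$ modulo $7$, which are not squares. In the remaining case $697=17\cdot41$. As $7$ is not a square modulo $17$, any integer of the form $u^2-7v^2$ that is divisible by $17$ is divisible by $17^2$.

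By Lemma~\ref{lem:equation}, the bundle $E$ does not bound. Since $S^4$ is simply connected, it does not virtually bound either.
\end{proof}

\begin{thebibliography}{HKMR12}

\bibitem[AB84]{AB} M.~F. Atiyah and R.~Bott, \emph{The moment map and equivariant cohomology}, Topology 23 (1984), 1--28.

\bibitem[BK19]{BK1} R.~Bamler and B.~Kleiner, \emph{Ricci flow and contractibility of spaces of metrics}, arXiv:1909.08710.

\bibitem[BK23]{BK2} R.~Bamler and B.~Kleiner, \emph{Ricci flow and diffeomorphism groups of 3-manifolds}, J. Amer. Math. Soc. 36 (2023), 563--589.

\bibitem[BK24]{BK3} R.~Bamler and B.~Kleiner, \emph{Diffeomorphism groups of prime 3-manifolds}, J. Reine Angew. Math. 806 (2024), 23--35.

\bibitem[BBS24]{BBS-finite} R.~Boyd, C.~Bregman and J.~Steinebrunner, \emph{Moduli spaces of 3-manifolds with boundary are finite}, arXiv:2404.12748.

\bibitem[BBS25]{BBS-handlebodies} R.~Boyd, C.~Bregman and J.~Steinebrunner, \emph{Extending families of homeomorphisms over 4-dimensional handlebodies}, arXiv preprint, March 2025.

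\bibitem[BBS26]{BBS-prime} R.~Boyd, C.~Bregman and J.~Steinebrunner, \emph{The prime decomposition fibre sequence for moduli spaces of reducible 3-manifolds}, arXiv:2604.02099.

\bibitem[CHS57]{CHS} S.~S. Chern, F.~Hirzebruch and J.-P. Serre, \emph{On the index of a fibered manifold}, Proc. Amer. Math. Soc. 8 (1957), 587--596.

\bibitem[EE69]{EE} C.~J. Earle and J.~Eells, \emph{A fibre bundle description of Teichm\"uller theory}, J. Differential Geom. 3 (1969), 19--43.

\bibitem[Ebe13]{Ebert} J.~Ebert, \emph{A vanishing theorem for characteristic classes of odd-dimensional manifold bundles}, J. Reine Angew. Math. 684 (2013), 1--29.

\bibitem[Ful93]{Fulton} W.~Fulton, \emph{Introduction to toric varieties}, Ann. of Math. Stud. 131, Princeton University Press, 1993.

\bibitem[Gab01]{Gabai} D.~Gabai, \emph{The Smale conjecture for hyperbolic 3-manifolds}, J. Differential Geom. 58 (2001), 113--149.

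\bibitem[GT11]{GT} J.~Giansiracusa and U.~Tillmann, \emph{Vanishing of universal characteristic classes for handlebody groups and boundary bundles}, arXiv:0910.5367.

\bibitem[GK73]{GK} K.~Grove and H.~Karcher, \emph{How to conjugate $C^1$-close group actions}, Math. Z. 132 (1973), 11--20.

\bibitem[Hat76]{Hatcher76} A.~Hatcher, \emph{Homeomorphisms of sufficiently large $P^2$-irreducible 3-manifolds}, Topology 15 (1976), 343--347.

\bibitem[Hat83]{Hatcher83} A.~Hatcher, \emph{A proof of the Smale conjecture, $\Diff(S^3)\simeq\mathrm O(4)$}, Ann. of Math. 117 (1983), 553--607.

\bibitem[Hat99]{Hatcher99} A.~Hatcher, \emph{Spaces of incompressible surfaces}, arXiv:math/9906074.

\bibitem[HKMR12]{HKMR} S.~Hong, J.~Kalliongis, D.~McCullough and J.~H. Rubinstein, \emph{Diffeomorphisms of elliptic 3-manifolds}, Lecture Notes in Math. 2055, Springer, 2012.

\bibitem[Iva76]{Ivanov} N.~V. Ivanov, \emph{Groups of diffeomorphisms of Waldhausen manifolds}, Zap. Nauchn. Sem. LOMI 66 (1976), 172--176.

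\bibitem[KPT24]{KPT} S.~Kang, J.~Park and M.~Taniguchi, \emph{Exotic Dehn twists and homotopy coherent group actions}, arXiv preprint, 2024.

\bibitem[Kul78]{Kulkarni} R.~S. Kulkarni, \emph{On the principle of uniformization}, J. Differential Geom. 13 (1978), 109--138.

\bibitem[LP72]{LP} F.~Laudenbach and V.~Po\'enaru, \emph{A note on 4-dimensional handlebodies}, Bull. Soc. Math. France 100 (1972), 337--344.

\bibitem[MS13]{MS} D.~McCullough and T.~Soma, \emph{The Smale conjecture for Seifert fibered spaces with hyperbolic base orbifold}, J. Differential Geom. 93 (2013), 327--353.

\bibitem[Mel79]{Melvin} P.~Melvin, \emph{Bordism of diffeomorphisms}, Topology 18 (1979), 173--175.

\bibitem[Mil56]{Milnor} J.~Milnor, \emph{On manifolds homeomorphic to the 7-sphere}, Ann. of Math. 64 (1956), 399--405.

\bibitem[OW71]{OW} P.~Orlik and P.~Wagreich, \emph{Isolated singularities of algebraic surfaces with $\C^*$ action}, Ann. of Math. 93 (1971), 205--228.

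\bibitem[Rok51]{Rokhlin} V.~A. Rokhlin, \emph{A three-dimensional manifold is the boundary of a four-dimensional one}, Dokl. Akad. Nauk SSSR 81 (1951), 355--357.

\bibitem[Sma59]{Smale} S.~Smale, \emph{Diffeomorphisms of the 2-sphere}, Proc. Amer. Math. Soc. 10 (1959), 621--626.

\bibitem[Wal68]{Waldhausen} F.~Waldhausen, \emph{On irreducible 3-manifolds which are sufficiently large}, Ann. of Math. 87 (1968), 56--88.

\end{thebibliography}

\end{document}
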